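\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\La}{\Lambda}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\wt}{\widetilde}
\newcommand{\vol}{\operatorname{vol}}

\title{\textbf{Kleinian groups with homeomorphic limit sets.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We classify the limit sets of convex cocompact Kleinian groups up to homeomorphism, which solves a problem of Ha\"issinsky, Paoluzzi and Walsh. The classification is a finite condition on a canonical decomposition of the underlying 3-manifolds. It yields an algorithm which decides whether two hyperbolic groups that are virtually 3-manifold groups have homeomorphic Gromov boundaries. We also classify connected limit sets up to homeomorphisms of the sphere.

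\section{Introduction}

The limit set of a convex cocompact Kleinian group is a copy of its Gromov boundary. It may be a Cantor set, a circle, a sphere or a Sierpi\'nski carpet, but infinitely many other spaces occur. P. Ha\"issinsky, L. Paoluzzi and G. Walsh \cite{HPW} posed the problem of classifying these groups by the topology of their limit sets, and asked what two groups with homeomorphic limit sets have in common. We give a necessary and sufficient condition, and we show that it can be checked by an algorithm.

A. Martin and J. \'Swi\k{a}tkowski \cite{MS} reduced the topological classification of Gromov boundaries to the case of 1-ended groups. C. Cashen and A. Martin \cite{CM} reduced it further, to a question about the rigid vertices of the JSJ splitting: one has to know which homeomorphisms exist between their boundaries, relative to the edge groups. For Kleinian groups, P. Ha\"issinsky and Y. Luo \cite{HLu} recently answered this question when the vertices contain no Sierpi\'nski carpet. In that case all homeomorphisms come from commensurations.

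A rigid vertex which does contain carpets can be flexible in some places and inflexible in others, and the JSJ splitting does not separate the two behaviours. We therefore begin with a different splitting, over closed surface groups, which isolates the carpets. The JSJ splitting is applied only to what is left. Its annuli end on the closed surfaces, and the way in which they do so is a part of the invariant.

\bigskip
Call a compact connected 3-manifold $M$ \emph{admissible} if it is orientable and irreducible, its boundary is nonempty and incompressible, $\pi_1M$ is an infinite hyperbolic group, and $M$ is not an $I$-bundle over a closed surface. Up to finite index, admissible manifolds account for all 1-ended convex cocompact Kleinian groups whose limit set is neither a circle nor a sphere.

Cut an admissible manifold $M$ along essential annuli and discs for as long as possible, and discard the balls. What remains is a union $C\subset M$ of acylindrical manifolds, which we call \emph{carpet pieces}. Each component of the complement of $C$ is either a collar of a component of $\partial M$, or is cut by its characteristic annuli into solid tori, $I$-bundles and \emph{rigid pieces}. The components of $\partial C$ and these annuli are the \emph{walls} of $M$.

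We compare two admissible manifolds by colouring their walls, equipped with orientation data, from a common palette. A colouring is \emph{coherent} if some colour occurs in both manifolds, and if any two walls of the same colour, one in each manifold, have matching pieces on each side. Matching pieces are of the same kind, and
\begin{itemize}
\item two carpet pieces, or two $I$-bundles, match when the same colours occur on their walls, regardless of multiplicities;
\item two solid tori match when the finite patterns of coloured walls in their universal covers are isomorphic;
\item two rigid pieces match when they have a common finite cover that respects the colours.
\end{itemize}
The precise conditions, with orientations, are in Definition \ref{coherent} and Proposition \ref{local}.

\begin{thm}\label{main}
Let $M$ and $M'$ be admissible. The Gromov boundaries of $\pi_1M$ and $\pi_1M'$ are homeomorphic if and only if the pair $(M,M')$ has a coherent colouring.
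\end{thm}

So the topology of the limit set determines the rigid pieces up to commensurability, while the interiors of the carpet pieces play no role. Together with \cite{MS}, Theorem \ref{main} classifies the limit sets of all convex cocompact Kleinian groups. The classification is effective.

\begin{thm}\label{algo}
There is an algorithm which takes finite presentations of two hyperbolic groups $G$ and $G'$, each virtually the fundamental group of a compact 3-manifold, and decides whether $\partial G$ and $\partial G'$ are homeomorphic.
\end{thm}

For comparison, among general hyperbolic groups one cannot even decide whether the boundary is simply connected \cite{SC}. Our method also describes the position of the limit set in the sphere.

\begin{thm}\label{ambient}
Let $\La,\La'\subset S^2$ be the limit sets of convex cocompact groups uniformizing admissible manifolds $M,M'$. Some homeomorphism of $S^2$ takes $\La$ onto $\La'$ if and only if $(M,M')$ has a coherent colouring when the components of $\partial M$ and $\partial M'$ are counted as additional walls. This condition is decidable from triangulations of $M$ and $M'$.
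\end{thm}

Groups with cusps or with degenerate ends are not treated here. The theorem of \cite{HLu} enters at one place only, in the description of matching rigid pieces. The idea of comparing graphs of groups through stable colourings comes from J. Behrstock and W. Neumann \cite{BN} and from \cite{CM}.

\bigskip
Section 2 collects facts on limit sets arranged along a tree. In Section 3 we construct the decomposition and show that every homeomorphism of limit sets respects it. Section 4 strengthens Whyburn's theorem on carpets, by prescribing the map on all peripheral circles at once. In Section 5 we determine when two pieces match. Theorem \ref{main} is proved in Section 6, and Theorems \ref{algo} and \ref{ambient} in Section 7.

\section{Trees of limit sets.}

The material of this section is standard; compare \cite{Bow,CM,Swi}. We include short proofs of the statements that we use.

\subsection{Cutting along a surface.}

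Until Section 7, $M$ and $M'$ are admissible, $G=\pi_1M$, and primes mark the objects associated to $M'$. By Thurston's hyperbolization theorem, $M=(\bbH^3\cup\Omega)/G$ for a convex cocompact action of $G$ with domain of discontinuity $\Omega\ne\emptyset$. All finitely generated subgroups of $G$ are then quasiconvex (see \cite{Mor} for both facts). The limit set $\La\cong\partial G$ is connected, since $\partial M$ is incompressible.

Lift a length metric from $M$ to the universal cover $\wt M$. For $Y\subset\wt M$, let $\La_Y\subset\La$ be the set of accumulation points of $Y$ at infinity. An \emph{elevation} of a compact connected $\pi_1$-injective submanifold $X\subset M$ is a component $\wt X$ of its preimage in $\wt M$. By quasiconvexity, $\La_{\wt X}$ is the Gromov boundary of $\pi_1X$. An indexed family of sets is \emph{null} if for each $\varepsilon>0$ only finitely many members have diameter at least $\varepsilon$.

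\medskip\noindent\textbf{The dual tree.}
Let $X$ as above be 3-dimensional, and let $F\subset X$ be a properly embedded two-sided surface with $\pi_1$-injective components. The preimage of $F$ in $\wt X$ has a dual tree $T$. An edge $e$ corresponds to a surface $F_e$, and a vertex $v$ to a closed complementary region $X_v$. We write $\La_e$ and $\La_v$ for their limit sets. If $e$ is oriented, let $X^+_e$ be the closed side of $F_e$ into which $e$ points and $X_e^-$ the other side, with limit sets $\La_e^+$ and $\La_e^-$.

\begin{lem}\label{tree}
\begin{itemize}
\item[(a)] $\La_e^+\cup\La_e^-=\La_{\wt X}$ and $\La_e^+\cap\La_e^-=\La_e$.
\item[(b)] The sets $\La_e^+$, for $e$ pointing away from a fixed vertex $v_0$, form a null family.
\item[(c)] If $T_0\subset T$ is a finite subtree, then $\La_{\wt X}$ is the union of the sets $\La_v$ with $v\in T_0$ and the sets $\La_e^+$ with $e$ leaving $T_0$.
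\item[(d)] $\La_v$ is the intersection of the sets $\La_e^-$ with $e$ leaving $v$.
\end{itemize}
\end{lem}

\begin{proof}
If sequences in $X_e^+$ and in $X_e^-$ converge to the same point, the geodesics joining them cross $F_e$ at points with the same limit. This gives (a).

The surfaces $F_e$ are uniformly quasiconvex. So are the sides $X_e^+$, because a geodesic can leave and re-enter $X_e^+$ only through $F_e$. For $o\in X_{v_0}$ and $e$ pointing away from $v_0$ we have $d(o,X_e^+)=d(o,F_e)$. The family $(F_e)$ is locally finite, and (b) follows.

A geodesic ray either returns to $\bigcup_{v\in T_0}X_v$ at arbitrarily late times, or eventually stays in one side $X^+_e$ with $e$ leaving $T_0$. This gives (c), and (d) follows from (a) and (c).
\end{proof}

\subsection{Gluing homeomorphisms.}

\begin{lem}\label{glue}
Let $T,T'$ be two dual trees as above in which all edges have nonempty limit sets, and let $\tau:T\to T'$ be an isomorphism. Suppose we are given homeomorphisms $f_v:\La_v\to\La_{\tau v}$ such that, for each edge $e=[v,w]$, the maps $f_v$ and $f_w$ agree on $\La_e$ and take it onto $\La_{\tau e}$. Then the maps $f_v$ extend to a homeomorphism $f:\La_{\wt X}\to\La_{\wt X'}$, and $f(\La_e^+)=\La_{\tau e}^+$ for all $e$.
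\end{lem}

\begin{proof}
By Lemma \ref{tree}(a), a point of $\La_v\cap\La_w$ lies in $\La_e$ for every edge $e$ between $v$ and $w$. So the maps $f_v$ define a map $f$ on $\bigcup_v\La_v$. If $\xi$ is outside this union, then at each vertex exactly one outgoing edge $e$ has $\xi\in\La_e^+$. These edges lead from $v_0$ along a ray $e_1,e_2,\dots$, and $\bigcap_n\La^+_{e_n}=\{\xi\}$ by (b). Let $f(\xi)$ be the unique point of $\bigcap_n\La^+_{\tau e_n}$. By construction and (a), we have $f(\La_e^+)\subset\La^+_{\tau e}$ for every oriented edge $e$. Note also that $\bigcup_v\La_v$ is dense, as it contains the nonempty sets $\La_{e_n}$.

To prove continuity, let $\xi_n\to\xi$ and $\varepsilon>0$. Choose a finite subtree $T_0\ni v_0$ such that $\La^+_{\tau e}$ has diameter less than $\varepsilon$ for each edge $e$ leaving $T_0$. The map $f$ is continuous on the compact set $L=\bigcup_{v\in T_0}\La_v$. By (c), every subsequence of $(\xi_n)$ has a further subsequence of one of three types.
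\begin{itemize}
\item All its terms lie in $L$. Then $f(\xi_n)\to f(\xi)$.
\item All its terms lie in one set $\La_e^+$, with $e$ leaving $T_0$. Then so does $\xi$, and $d(f(\xi_n),f(\xi))<\varepsilon$.
\item Its terms lie in sets $\La^+_{e_n}$, for distinct edges $e_n$ leaving $T_0$. Pick $\eta_n\in\La_{e_n}\subset L$. Then $\eta_n\to\xi$ by (b), so $f(\eta_n)\to f(\xi)$, while $d(f(\xi_n),f(\eta_n))<\varepsilon$.
\end{itemize}
Hence $\limsup d(f(\xi_n),f(\xi))\le\varepsilon$, and $f$ is continuous. The same construction for $\tau^{-1}$ gives a continuous map which is inverse to $f$ on dense sets, and so everywhere.
\end{proof}

\section{Canonical decomposition of an admissible manifold.}

\subsection{Carpet pieces.}

A properly embedded annulus is \emph{essential} if it is incompressible and not parallel into the boundary. We define submanifolds $X_0\supset X_1\supset\cdots$ of $M$. Let $X_0$ be $M$ with an open collar of its boundary removed. If $X_i$ contains an essential annulus $A_i$, cut $X_i$ along it, by removing an open regular neighbourhood. Then cut along compressing discs until the boundary is incompressible, discard all balls, and remove an open collar of the boundary. The result, which may be empty, is $X_{i+1}$. All components of all $X_i$ are irreducible and $\pi_1$-injective in $M$, and their boundaries are closed incompressible surfaces in $M$.

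\begin{lem}\label{stop}
This process stops after finitely many steps.
\end{lem}

\begin{proof}
Suppose not. Let $W_i$ be the component of $\overline{X_i\setminus X_{i+1}}$ that contains $A_i$. By Kneser--Haken finiteness \cite{Hem}, disjoint closed incompressible surfaces cut $M$ into regions of which only a bounded number are not products. The surfaces $\partial X_i$ are disjoint, so $W_i\cong\Sigma_i\times[0,1]$ for all large $i$.

If only one boundary component of such a $W_i$ lay in $\partial X_i$, it would contain $\partial A_i$. Then $A_i$ would be parallel into it by \cite[Proposition 3.1]{Wal}, which is excluded. So both lie in $\partial X_i$, and $W_i$ is a whole component of $X_i$. Thus $X_{i+1}$ has fewer components than $X_i$ for all large $i$, which is absurd.
\end{proof}

Fix one run of the process and let $C$ be its last term. The components of $C$ are the \emph{carpet pieces}, and the components of $\overline{M\setminus C}$ are the \emph{shells}. Every connected set removed in the process touches the part removed before it. Hence every shell contains a component of $\partial M$.

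A carpet piece contains no essential annulus. By Thurston's theorem applied to its double, it has a hyperbolic metric with totally geodesic boundary. So the limit set of an elevation is a Sierpi\'nski carpet, modelled on the complement of a family of round discs in $S^2$ with disjoint closures. Its peripheral circles are the limit sets of the boundary components of the elevation. We use two classical properties of a carpet \cite{Why}: no finite set separates it, and its peripheral circles are exactly the simple closed curves that do not separate it.

The elevations of the components of $\partial C$ will be called \emph{planes}. From now on $T$ is the tree dual to the planes. Each of its edges joins a \emph{carpet vertex} to a \emph{shell vertex}.

\begin{prop}\label{maxcarpet}
Every subset of $\La$ homeomorphic to the Sierpi\'nski carpet lies in $\La_v$ for exactly one vertex $v$ of $T$, and $v$ is a carpet vertex. Thus the carpet vertices correspond bijectively to the maximal carpets in $\La$, and the limit set of a shell vertex contains no carpet.
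\end{prop}

\begin{proof}
Let $K$ be a carpet contained in $\La_{\wt X}$, where $X$ is a component that is about to be cut along a disc or an annulus. For an edge $e$ of the tree dual to this cut, $\La_e$ has at most two points. So $K\setminus\La_e$ is connected, and by Lemma \ref{tree}(a) exactly one orientation of $e$ gives $K\subset\La_e^+$. By (b), no infinite ray follows these orientations. Hence there is a vertex towards which all its edges point, and by (d) its limit set contains $K$.

Apply this to all the cuts in turn. Since balls have empty limit sets, $K\subset\La_v$ for a carpet vertex $v$ of $T$. For any other vertex $w$, the set $\La_v\cap\La_w$ lies in a circle $\La_e$, so it cannot contain $K$.
\end{proof}

\begin{prop}\label{treeinv}
Every homeomorphism $f:\La\to\La'$ induces a unique isomorphism $\tau:T\to T'$ which preserves the kinds of vertices and satisfies $f(\La_v)=\La_{\tau v}$ and $f(\La_e)=\La_{\tau e}$ for all vertices $v$ and edges $e$.
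\end{prop}

\begin{proof}
By Proposition \ref{maxcarpet}, $f$ induces a bijection of carpet vertices. If there are none, both trees are points. Otherwise $f$ also induces a bijection of edges, because an edge is a pair consisting of a maximal carpet and one of its peripheral circles.

Let $e$ be an edge, oriented away from its carpet vertex $v$, and put $U_e=\La_e^-\setminus\La_e$. This set is open and closed in $\La\setminus\La_e$. Since distinct peripheral circles are disjoint, Lemma \ref{tree} gives
$$U_e=(\La_v\setminus\La_e)\cup\bigcup_{d\ne e}\La_d^+,$$
where $d$ runs over the other edges leaving $v$. Each $\La_d^+$ is connected, because the union and the intersection of the closed sets $\La_d^\pm$ are connected. It meets the connected set $\La_v\setminus\La_e$. Hence $U_e$ is the component of $\La\setminus\La_e$ that contains $\La_v\setminus\La_e$, and $f$ respects the sets $U_e$.

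A carpet vertex $u$ is on the same side of $e$ as $v$ if and only if $\La_u$ meets $U_e$. So our bijections preserve the separation of carpet vertices by edges. Two distinct edges share a shell vertex exactly when they are the two edges separating their carpet vertices, and no other edge does so. The bijections therefore extend uniquely to an isomorphism of trees. Finally, for a shell vertex $w$ we have $\La_w=\La\setminus\bigcup_{e\ni w}U_e$ by Lemma \ref{tree}(d).
\end{proof}

\begin{remark}
Hierarchies that end in carpet groups were used in \cite{Hai,HLe}, and carpets inside limit sets are central to \cite{HLu}. We claim no novelty for the construction of $C$.
\end{remark}

\subsection{Pieces of a shell.}

Suppose a shell $N$ is an $I$-bundle over a closed surface. It contains a component of $\partial M$ and is not all of $M$, so it is a product between a component of $\partial M$ and a component of $\partial C$. We then call $N$ a \emph{collar}, and leave it uncut. Every other shell is an admissible manifold, and its limit set is not a circle. To such shells we apply the characteristic annulus decomposition \cite{JS,Joh}. Its dual tree is a subdivision of Bowditch's tree \cite{Bow}. The version below is the \emph{balanced annulus decomposition} of \cite{HLe}.

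\begin{thm}[Jaco--Shalen, Johannson, Bowditch]\label{jsj}
An admissible manifold $N$ contains a system of disjoint essential annuli which cuts it into pieces of the following three kinds:
\begin{itemize}
\item solid tori;
\item $I$-bundles over compact surfaces with nonempty boundary and negative Euler characteristic, in which the annuli form the bundle over the boundary;
\item rigid pieces, which are not of the previous kinds and are acylindrical when pared along the annuli.
\end{itemize}
Each annulus has a solid torus on exactly one side. A homeomorphism $f$ between the Gromov boundaries of the fundamental groups of two such manifolds induces a unique isomorphism $\tau$ of the dual trees with $f(\La_v)=\La_{\tau v}$. It preserves the kinds of vertices, and $f(\La^+_e)=\La^+_{\tau e}$.
\end{thm}

The \emph{pieces} of $M$ are the carpet pieces, the collars, and the pieces of the other shells. Their elevations are called \emph{blocks}, and the elevations of the annuli are called \emph{strips}. For a strip $e$, the sets $\La_e^\pm$ are always taken inside the limit set of the elevated shell that contains $e$. A shell other than a collar contains at least one annulus, since otherwise its limit set would be a carpet.

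The next lemma shows that the limit sets record how planes meet strips and blocks.

\begin{lem}\label{planes}
Let $P$ be a boundary component of an elevated shell, and let $e$ be a strip and $B$ a block in this elevation.
\begin{itemize}
\item[(a)] $P$ meets $e$ if and only if $\La_P$ meets both sets $\La_e^\pm\setminus\La_e$. In this case $P\cap e$ is a single line, and the sets $\La_P\cap\La_e^\pm$ are the two arcs of the circle $\La_P$ with endpoints $\La_e$.
\item[(b)] $P$ meets $B$ if and only if $\La_P$ meets $\La_d^-\setminus\La_d$ for every strip $d$ leaving $B$.
\item[(c)] If $P$ meets $B$, then $P\cap B$ is connected and $\La_P\cap\La_B=\La_{P\cap B}\neq\emptyset$. The rest of $\La_P$ is the disjoint union of the interiors of the arcs $\La_P\cap\La_d^+$, where $d$ runs over the strips leaving $B$ that meet $P$.
\end{itemize}
\end{lem}

\begin{proof}
An arc joining the two boundary curves of an essential annulus inside it is not homotopic, with fixed endpoints, into the boundary of the shell. So the two boundary lines of $e$ lie in different boundary components of the elevation. If $P$ meets $e$, the line $P\cap e$ therefore cuts $P$ into two half-planes on opposite sides of $e$. Their limit sets are the two arcs with endpoints $\La_e$. If $P$ misses $e$, then $\La_P$ lies in one of the sets $\La_e^\pm$. With Lemma \ref{tree}(a), this proves (a).

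The surface $P$ misses $B$ exactly when it lies strictly beyond some strip leaving $B$, and (b) follows. If $P$ meets $B$, then $P\cap B$ is obtained from $P$ by deleting disjoint open half-planes, one for each strip $d$ in (c). This gives (c).
\end{proof}

We call $\La_P\cap\La_d^+$ the \emph{arc of $P$ beyond $d$}.

\subsection{Flags and isomorphisms of blocks.}

\noindent\textbf{Flags.}
A \emph{flag} is either an oriented plane, or a strip $e$ together with an ordering of the two points of $\La_e$ and an ordering of the (at most two) planes that meet $e$. We identify orientations of a plane $P$ with orientations of the circle $\La_P$. There are two \emph{reversals} of a flag. One reverses the orientation of the plane, or the ordering of $\La_e$. The other reverses the ordering of the planes that meet a strip. Together they act transitively on the flags of a given plane or strip.

There are finitely many $G$-orbits of flags, and at least one. They correspond to the oriented components of $\partial C$, and to the annuli equipped with an orientation of the core curve and an ordering of those boundary curves that lie in $\partial C$.

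The planes \emph{at} a block $B$ are those that meet it. The strips at a block in a shell are those on its boundary. By convention there are no strips at a carpet block. A flag is at $B$ if its plane or strip is.

\medskip\noindent\textbf{Isomorphisms.}
Let $B,B'$ be blocks of the same kind. An \emph{isomorphism} $\phi:B\to B'$ consists of a homeomorphism $\La_B\to\La_{B'}$, a bijection between the strips at $B$ and at $B'$, and a bijection between the planes at $B$ and at $B'$, such that
$$\phi(\La_e)=\La_{\phi e},\qquad \phi(\La_P\cap\La_B)=\La_{\phi P}\cap\La_{B'},\qquad P\cap e\neq\emptyset\iff\phi P\cap\phi e\ne\emptyset.$$

An isomorphism clearly acts on the strip flags at $B$. It acts on oriented planes as follows. By Lemma \ref{planes}(c), we can extend $\phi$ from $\La_P\cap\La_B$ to a bijection $\La_P\to\La_{\phi P}$ which maps the arc beyond each strip $d$ homeomorphically onto the arc beyond $\phi d$. The arcs form null families, so the extension is a homeomorphism. Two such extensions differ by a homeomorphism that fixes $\La_P\cap\La_B$ and preserves each arc. They therefore transport orientations in the same way. This action on flags commutes with the reversals.

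\begin{prop}\label{natural}
A homeomorphism $f:\La\to\La'$ induces bijections of blocks, of strips, of planes and of flags. These are compatible with composition and with the action of the deck groups. On each block, $f$ restricts to an isomorphism which acts on flags as $f$ does.
\end{prop}

\begin{proof}
Proposition \ref{treeinv} gives the bijections of carpet blocks, planes and elevated shells. Collars go to collars, since only their limit sets are circles. In the other shells, Theorem \ref{jsj} gives the bijections of blocks and strips. Incidence with planes is preserved by Lemma \ref{planes}(a) and (b). Orientations of a plane $P$ are transported by $f|_{\La_P}$, which is one of the extensions used above. The compatibility statements follow from uniqueness.
\end{proof}

\section{Homeomorphisms of carpets with prescribed boundary values.}

Whyburn \cite{Why} proved that all Sierpi\'nski carpets are homeomorphic, and that the homeomorphism can be prescribed on one peripheral circle. This is not enough for us. A shell with rigid pieces may allow only very special maps of its circles, and there is a shell behind every peripheral circle.

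Let $K,K'\subset S^2$ be carpets, with complementary discs $(D_i)_{i\ge1}$ and $(D'_j)_{j\ge1}$. Orient each peripheral circle as the boundary of its disc. Suppose the circles are coloured, and call a colour \emph{dense} in a carpet if every nonempty open subset contains a peripheral circle of that colour.

\begin{prop}\label{carpet}
Assume that every colour is dense in both $K$ and $K'$, and that $\partial D_1$ and $\partial D'_1$ have the same colour. For each pair of circles of the same colour, let $g_{ij}:\partial D_i\to\partial D'_j$ be an orientation preserving homeomorphism. Then there are a colour preserving bijection $\sigma$ of the indices, with $\sigma(1)=1$, and a homeomorphism $f:K\to K'$ such that $f|_{\partial D_i}=g_{i\sigma(i)}$ for all $i$.
\end{prop}

The proof combines a back-and-forth argument, as in \cite{MS}, with approximation of inverse limits, as in \cite{Bro,Jak}.

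\begin{proof}
For a finite set $I$ of indices, let $K_I$ be the quotient of $K$ in which each circle $\partial D_i$ with $i\notin I$ is collapsed to a point. Collapsing the corresponding closed discs in $S^2$ gives a sphere, by Moore's theorem \cite{Moo}. So $K_I$ is a compact oriented planar surface with boundary circles $\partial D_i$, $i\in I$. The collapsed points lie in its interior, and those of each colour are dense. If $I_1\subset I_2\subset\cdots$ exhausts the indices, then $K$ is the inverse limit of the surfaces $K_{I_n}$.

We construct sets $I_n,J_n$ of cardinality $n$, and a colour preserving bijection $\sigma:I_n\to J_n$. Write $Y_n=K_{I_n}$ and $Y_n'=K'_{J_n}$, and let $p_n:Y_{n+1}\to Y_n$ and $p'_n:Y'_{n+1}\to Y'_n$ be the projections. We also construct metrics $d_n,d'_n$ on these surfaces and orientation preserving homeomorphisms $h_n:Y_n\to Y'_n$ such that
\begin{itemize}
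\item[(i)] $h_n=g_{i\sigma(i)}$ on $\partial D_i$ for $i\in I_n$;
\item[(ii)] $h_n$ is an isometry, and $p_n,p'_n$ are 1-Lipschitz;
\item[(iii)] $d'_n\big(p'_nh_{n+1}(y),h_np_n(y)\big)\le2^{-n}$ for all $y\in Y_{n+1}$.
\end{itemize}
Put $I_1=J_1=\{1\}$. Then $Y_1$ and $Y_1'$ are discs. Extend $g_{11}$ to a homeomorphism $h_1$, and choose metrics that make it an isometry.

\medskip\noindent\textbf{The inductive step.}
If $n$ is odd, let $i$ be the least index outside $I_n$, and let $a\in Y_n$ be its collapsed point. Choose a closed disc $E$ of diameter less than $2^{-n}$ in the interior of $Y_n$, with $a$ in its interior, and put $E'=h_n(E)$. In the interior of $E'$ choose a collapsed point with the colour of $a$, and let $j$ be its index. If $n$ is even, exchange the roles of the two carpets, starting from the least $j\notin J_n$. In both cases add $i$ to $I_n$, add $j$ to $J_n$, and set $\sigma(i)=j$.

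The map $p_n$ collapses $\partial D_i$ to a point and is a homeomorphism elsewhere. So $p_n^{-1}(E)$ is an annulus bounded by $\partial D_i$ and a copy of $\partial E$. The same holds for $(p_n')^{-1}(E')$. Outside the first annulus, and on $\partial E$, put $h_{n+1}=(p'_n)^{-1}h_np_n$. On $\partial D_i$ put $h_{n+1}=g_{ij}$. Both boundary maps preserve orientation, so they extend to a homeomorphism of the annuli. This gives (i). It also gives (iii), since the two points there either coincide or both lie in $E'$.

Let $d_{n+1}$ be the sum of any compatible metric on $Y_{n+1}$, the pull-back of $d_n$ by $p_n$, and the pull-back of $d_n'$ by $p_n'h_{n+1}$. Transport it by $h_{n+1}$ to get $d'_{n+1}$. Then (ii) holds.

\medskip\noindent\textbf{The limit.}
The alternation ensures that $\sigma$ is a bijection of all the indices. Let $\pi_n:K\to Y_n$ and $\pi'_n:K'\to Y_n'$ be the quotient maps. Fix $m$. By (ii) and (iii), the maps $p'_m\cdots p'_{n-1}h_n\pi_n:K\to Y'_m$ converge uniformly as $n\to\infty$. The limits are compatible with the projections, so they define a continuous map $f:K\to K'$ with
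$$d'_m\big(\pi_m'f(y),h_m\pi_m(y)\big)\le2^{1-m}\quad\text{for all }y\in K.\leqno(4.1.1)$$
For $y\ne z$, the numbers $d_m(\pi_my,\pi_mz)$ are nondecreasing and eventually positive. By (4.1.1) and (ii) we get $\pi_m'f(y)\ne\pi_m'f(z)$ for large $m$, so $f$ is injective.

By (4.1.1), the image of $\pi'_mf$ is $2^{1-m}$-dense in $Y'_m$. Projecting to a fixed $Y'_l$ and letting $m\to\infty$, we see that the compact set $f(K)$ maps onto every $Y_l'$. Hence $f$ is onto, and it is a homeomorphism. By (i) it has the required boundary values.
\end{proof}

\section{Colourings and matching of blocks.}

\subsection{Coherent colourings.}

\begin{defn}\label{coherent}
A \emph{colouring} of $(M,M')$ assigns a colour to each flag of $\wt M$ and of $\wt M'$, invariantly under $G$ and $G'$. We require that two flags of the same colour are both oriented planes or both strip flags, and that they still have equal colours after the same reversal is applied to both.

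A colouring is \emph{coherent} if some colour occurs in both $\wt M$ and $\wt M'$, and the following holds whenever flags $x$ of $\wt M$ and $x'$ of $\wt M'$ have the same colour. On each of the two sides of the plane or strip of $x$, there is a block $B$ with $x$ at $B$, and a colour preserving isomorphism from $B$ to a block of $\wt M'$ that takes $x$ to $x'$.
\end{defn}

On the shell side of a plane there may be many blocks, and only one of them is required to have such an isomorphism. Note that an isomorphism which preserves the colour of one flag on each plane and each strip at $B$ preserves all colours.

To make the definition explicit we need two more terms. An orientation of a carpet block orients all the planes at it, and we call these flags \emph{positive}. An $I$-bundle block has the form $\wt F\times[0,1]$, where $\wt F$ is the universal cover of the base. Each plane at it contains $\wt F\times\{0\}$ or $\wt F\times\{1\}$, and so meets all its strips. A \emph{framing} of this block is an orientation of $\wt F$ together with an ordering of the planes at the block. A framing induces one flag on each of these planes and, through the boundary orientation of $\partial\wt F$, one flag on each strip.

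\begin{prop}\label{local}
Fix a colouring. Let $B,B'$ be blocks of the same kind, covering pieces $R,R'$, and let $x,x'$ be flags at them of the same colour. A colour preserving isomorphism $B\to B'$ taking $x$ to $x'$ exists if and only if the following holds.
\begin{itemize}
\item[(1)] Collars: always.
\item[(2)] Solid tori: there are bijections between the two limit points, the finitely many strips and the finitely many planes of $B$ and of $B'$ which preserve incidence and colours and take $x$ to $x'$.
\item[(3)] Carpet blocks: when $B$ and $B'$ are oriented so that $x$ and $x'$ are positive, their positive flags have the same set of colours.
\item[(4)] $I$-bundles: there are framings inducing $x$ and $x'$ for which the induced strip flags have the same set of colours, and the induced oriented planes have the same ordered list of colours. If $x,x'$ are oriented planes, they are to come first in the lists.
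\item[(5)] Rigid blocks: there is a homeomorphism between finite covers of $R$ and $R'$ which respects the preimages of the annuli and of $\partial C,\partial C'$, and which has a colour preserving lift $B\to B'$ taking $x$ to $x'$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of (1)--(4)]
Parts (1) and (2) restate the definition.

(3) In the round models, the positive flags orient all peripheral circles consistently with one orientation of the sphere. A homeomorphism between two carpets extends over the complementary discs to a homeomorphism of spheres. So if it takes one positive flag to a positive flag, it does so for all of them. This proves necessity.

The stabilizer of $B$ preserves orientation and colours and acts minimally on $\La_B$, and the peripheral circles form a null family. Hence each colour that occurs on a positive flag is dense. The same holds for $B'$, and Proposition \ref{carpet} gives sufficiency.

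(4) The set $\La_B$ is a cyclically ordered Cantor set, and the pairs $\La_e$ are the endpoints of its gaps. Collapsing each pair gives a circle. An isomorphism descends to a homeomorphism of these circles, so it preserves or reverses the cyclic order. It therefore takes framings to framings and induced flags to induced flags. This proves necessity.

Conversely, a finite index subgroup of the stabilizer of $B$ preserves the framing and acts minimally on $\La_B$. So between any two gaps there are gaps of all the colours that occur, and likewise for $B'$. Start from a pair of gaps of the same colour, namely those of $x$ and $x'$ if these are strip flags. Cantor's back-and-forth argument gives a bijection of gaps that preserves colours and cyclic order. It extends to a homeomorphism $\La_B\to\La_{B'}$. Matching the planes in order gives the required isomorphism.
\end{proof}

\subsection{Rigid blocks.}

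Let $B$ be a block covering a rigid piece $R$. By Thurston's theorem \cite{Mor}, the complement of the annuli in $R$ has a complete hyperbolic metric with totally geodesic boundary and finite volume, which we denote by $\vol R$. Its universal cover is a convex set $H_B\subset\bbH^3$, and its holonomy $\Gamma_B$ is geometrically finite. The limit set $\Pi_B$ of $\Gamma_B$ is a \emph{Schottky set}, that is, the complement of a family of at least three disjoint open round discs. By \cite{Flo}, there is an equivariant quotient map $q:\La_B\to\Pi_B$ whose nontrivial fibres are the pairs $\La_e$, for $e$ a strip at $B$.

\begin{thm}[Ha\"issinsky--Luo \cite{HLu}]\label{HL}
Suppose that the limit sets of two geometrically finite Kleinian groups are Schottky sets which contain no Sierpi\'nski carpet. Then every homeomorphism between these limit sets is induced by an isometry of $\bbH^3$.
\end{thm}

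\begin{lem}\label{free}
For a rigid block $B$, the set $\Pi_B$ contains no Sierpi\'nski carpet.
\end{lem}

\begin{proof}
Suppose $K\subset\Pi_B$ is a carpet. Collapsing its peripheral circles gives a map $\pi:K\to S^2$. Let $Z\subset S^2$ be the countable set consisting of the collapsed points and of the images of those points $q(\La_e)$ that lie in $K$. Almost every rotation of a fixed carpet of zero area gives a carpet $L$ disjoint from $Z$. The map $\pi q$ takes the compact set $q^{-1}\pi^{-1}(L)\subset\La_B$ bijectively onto $L$. So $\La_B$ contains a carpet, contrary to Proposition \ref{maxcarpet}.
\end{proof}

Fix a rational $v_0>0$ which bounds from below the covolumes of all lattices in $\operatorname{Isom}\bbH^3$ \cite{KM}.

\begin{lem}\label{rigid}
Let $B,B'$ cover rigid pieces $R,R'$, and let $\phi:\La_B\to\La_{B'}$ be a homeomorphism that matches the pairs $\La_e$ bijectively. Then $\phi$ is the boundary map of a lift of a homeomorphism $\hat R\to\hat R'$ between finite covers which respects the preimages of the annuli. The covers can be chosen of degree at most $\max(\vol R,\vol R')/v_0$.
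\end{lem}

\begin{proof}
The map $\phi$ descends to a homeomorphism $\Pi_B\to\Pi_{B'}$. By Lemma \ref{free} and Theorem \ref{HL}, this is induced by an isometry $\mu$, and $\mu(H_B)=H_{B'}$.

Let $S$ be the group of isometries that preserve $H_B$. It is discrete, because it permutes the locally finite family of boundary planes of $H_B$, and $\Pi_B$ is not contained in a round circle. Together with the reflections in these planes it generates a lattice of covolume $\vol(H_B/S)$, so $\vol(H_B/S)\ge v_0$. Hence the subgroups $\Gamma_B$ and $\mu^{-1}\Gamma_{B'}\mu$ have index at most $n=\max(\vol R,\vol R')/v_0$ in $S$. Their intersection has index at most $n$ in each of them.

Thus $\mu$ descends to an isometry between covers of degree at most $n$. Truncating the cusps gives the homeomorphism $\hat R\to\hat R'$. The boundary map of the corresponding lift covers $\mu$. So it agrees with $\phi$ outside a countable set, and hence everywhere.
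\end{proof}

\begin{proof}[Proof of Proposition \ref{local}(5)]
A lift as in the statement is a quasi-isometry. Its boundary map and its action on strips and planes form the required isomorphism.

Conversely, apply Lemma \ref{rigid} to an isomorphism $\phi$. A strip $e$ at $B$ is determined by $\La_e$. A component of the complement of the strips in $\partial B$ is also determined by its limit set, which $q$ maps onto the corresponding round circle. For a plane $P$ at $B$, the set $P\cap B$ is such a component, with limit set $\La_P\cap\La_B$ by Lemma \ref{planes}(c). So the lift given by the lemma acts on strips, planes and flags as $\phi$ does. In particular, it respects the preimages of $\partial C$ and $\partial C'$.
\end{proof}

\section{The proof of Theorem \ref{main}.}

\noindent\textbf{Necessity.}
Suppose that $\La\cong\La'$. Give two flags the same colour when some homeomorphism between the corresponding limit sets (each of which is $\La$ or $\La'$) takes one to the other. By Proposition \ref{natural} this defines a colouring, and every colour occurs in both $\wt M$ and $\wt M'$. If a homeomorphism takes $x$ to $x'$, then its restriction to any block at which $x$ lies is a colour preserving isomorphism taking $x$ to $x'$. So the colouring is coherent.

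\medskip\noindent\textbf{Sufficiency.}
Fix a coherent colouring. We first construct maps of shells, and then fit the carpets to them.

Let $w,w'$ be shell vertices of $T,T'$. A \emph{good map} from $w$ to $w'$ is a homeomorphism $f:\La_w\to\La_{w'}$, together with a bijection $P\mapsto P'$ between the planes of the two elevated shells, such that $f(\La_P)=\La_{P'}$ and $f$ preserves the colours of oriented planes.

\begin{lem}\label{good}
A colour preserving isomorphism $\phi:B_0\to B_0'$ between blocks in shells extends to a good map, which acts as $\phi$ on the oriented planes at $B_0$.
\end{lem}

\begin{proof}
For collars there is nothing to prove. Otherwise we define a colour preserving isomorphism $\phi_B$ for every block $B$ of the elevated shell, by induction on the distance from $B_0$ in the tree dual to the strips. Put $\phi_{B_0}=\phi$.

Suppose that $\phi_B:B\to B'$ is defined, and that a strip $e$ leads from $B$ to a new block $D$. Let $D'$ be the block across $\phi_Be$ from $B'$, and choose a flag $x$ on $e$. The flags $x$ and $\phi_Bx$ have the same colour. So coherence gives a colour preserving isomorphism $\phi_D$, defined on $D$, with $\phi_Dx=\phi_Bx$. Its target is $D'$, because exactly one side of each strip is a solid torus block. The equality $\phi_Dx=\phi_Bx$ says that $\phi_D$ and $\phi_B$ agree on $\La_e$ and on the planes that meet $e$.

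The resulting map of dual trees is bijective on the edges at each vertex, so it is an isomorphism $\tau$. Lemma \ref{glue} gives a homeomorphism $f$ which extends all the maps $\phi_B$ and satisfies $f(\La_e^+)=\La^+_{\tau e}$.

Let $P$ be a plane of the elevated shell. The blocks that meet $P$ span a subtree, whose edges are the strips that meet $P$. Hence all the corresponding isomorphisms $\phi_B$ take $P$ to the same plane $P'$. The same holds for their inverses, so $P\mapsto P'$ is a bijection.

The union of the sets $\La_P\cap\La_B$ over these blocks is nonempty and invariant under the stabilizer of $P$. This stabilizer is a closed surface group, so the union is dense in $\La_P$. It follows that $f(\La_P)\subset\La_{P'}$, and equality holds by symmetry.

Finally, let $B$ be any block that meets $P$. The map $f|_{\La_P}$ extends $\phi_B$ and takes the arc beyond each strip $d$ at $B$ to the arc beyond $\phi_Bd$. So it transports orientations of $P$ as $\phi_B$ does, and it preserves their colours.
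\end{proof}

Let $x$ and $x'$ be oriented planes of $\wt M$ and $\wt M'$ with the same colour. By coherence on the shell side and Lemma \ref{good}, there is a good map between the adjacent shell vertices that takes $x$ to $x'$. Fix one such map $F_{x,x'}$ for every such pair.

We now construct an isomorphism $\tau:T\to T'$ and homeomorphisms $f_v:\La_v\to\La_{\tau v}$, with a good map at each shell vertex. Some colour occurs in both $\wt M$ and $\wt M'$, and every plane or strip has a shell on at least one side. So coherence and Lemma \ref{good} provide a good map at one shell vertex, which we take as the root.

Suppose that a good map $f_w$ has been chosen, and that a plane $P$ leads from $w$ to a new carpet block $B$. The corresponding plane $P'$ leads from $\tau w$ to a carpet block $B'$. Let $x_1$ be an orientation of $P$, and let $x_1'$ be its image under $f_w$. These flags have the same colour. Orient $B$ and $B'$ so that they are positive. By coherence and Proposition \ref{local}(3), the positive flags $x_1,x_2,\dots$ at $B$ and $x_1',x_2',\dots$ at $B'$ have the same set of colours. As we saw there, each of these colours is dense.

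Apply Proposition \ref{carpet}, where $g_{11}$ is the restriction of $f_w$, and every other $g_{ij}$ is the restriction of $F_{x_i,x_j'}$. We get a homeomorphism $f_B:\La_B\to\La_{B'}$ and a bijection $\sigma$ between the edges of $T$ at $B$ and the edges of $T'$ at $B'$. Use $\sigma$ to extend $\tau$. For $i\ge2$, assign the good map $F_{x_i,x'_{\sigma(i)}}$ to the shell vertex behind $x_i$. Then $f_B$ agrees, on each peripheral circle, with the map at the adjacent shell vertex.

Continuing outwards from the root, we obtain an isomorphism $\tau$ and maps $f_v$ that satisfy the hypotheses of Lemma \ref{glue}. Hence $\La\cong\La'$.\qed

\section{The algorithm, and homeomorphisms of the sphere.}

\subsection{Deciding the condition.}

\begin{prop}\label{decide}
Given triangulations of admissible manifolds $M$ and $M'$, one can decide whether $(M,M')$ has a coherent colouring.
\end{prop}

\begin{proof}
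Normal surface theory finds compressing discs and essential annuli, constructs the characteristic annulus decomposition, and recognizes its solid tori and $I$-bundles \cite{JT,Mat}. By Lemma \ref{stop}, we can therefore compute the pieces and the walls of $M$ and $M'$.

Up to renaming the colours, a colouring is a partition of the finite set of orbits of flags. So it is enough to test one colouring for coherence. By invariance, this amounts to finitely many questions of the following form. Given two pieces and two orbits of flags, is there a colour preserving isomorphism between blocks over these pieces which takes a flag in the first orbit to a flag in the second?

We use Proposition \ref{local}. In cases (1) and (2) the data are finite and can be read from the pieces. In case (3) we compare the oriented boundary components of two carpet pieces. In case (4) we compare the walls of two $I$-bundles, after passing to the product double cover if a bundle is twisted.

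Consider case (5). The double of $R$ along the complement of the annuli in $\partial R$ is a hyperbolic manifold of volume $2\vol R$. This volume is at most the number of tetrahedra in a triangulation times the volume of the regular ideal tetrahedron \cite{Thu}. So Lemma \ref{rigid} gives a computable bound on the degrees, and we can list the pairs of covers $\hat R,\hat R'$ to be examined.

For each pair, we need the bijections that homeomorphisms $\hat R\to\hat R'$ respecting the annuli induce on two finite sets. These are the set of oriented boundary curves of the annuli, and the set of oriented components of the rest of the boundary. Such bijections determine whether the conditions in (5) hold.

Consider an isomorphism $\pi_1\hat R\to\pi_1\hat R'$ which matches the conjugacy classes of the subgroups carried by the annuli. It induces an equivariant homeomorphism $\Pi_B\to\Pi_{B'}$. By Theorem \ref{HL}, it is realized by an isometry, and hence by a PL homeomorphism that respects the annuli. Given the isomorphism, such a homeomorphism can be found by enumerating simplicial isomorphisms of subdivisions.

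F. Dahmani and V. Guirardel \cite[Theorem 8.1]{DG} give an algorithm which decides whether two hyperbolic groups are isomorphic by a map that takes one given finite list of conjugacy classes to another. They also compute generators for the group of outer automorphisms that fix such a list. Apply this to each of the finitely many ways of matching the oriented core curves. Whenever an isomorphism exists, find one by enumeration. Realize it, and the generators, by homeomorphisms. Their actions on the two finite sets, and the compositions of these actions, give all the required bijections.
\end{proof}

\noindent{\bf Proof of Theorem \ref{algo}.}
By the prime decomposition and the loop theorem, $G$ has a finite index subgroup isomorphic to
$$F_r*\pi_1M_1*\dots*\pi_1M_k,$$
where $F_r$ is free of rank $r$, and each $M_j$ is a compact orientable irreducible 3-manifold with incompressible (possibly empty) boundary and infinite fundamental group. We find such a description by enumerating finite index subgroups, triangulated manifolds and isomorphisms. Irreducibility and incompressibility are decidable \cite{JT,Mat}. So is the finiteness of $\pi_1M_j$, since a free factor of a hyperbolic group is hyperbolic. We do the same for $G'$.

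The groups $\pi_1M_j$ are 1-ended, so $r$ and $k$ determine the number of ends of $G$. Groups with different numbers of ends have non-homeomorphic boundaries, and the cases of 0 and 2 ends are trivial. By \cite{MS}, two hyperbolic groups with infinitely many ends have homeomorphic boundaries exactly when the boundaries of their 1-ended factors realize the same set of homeomorphism types.

It remains to compare 1-ended factors. If $M_j$ is closed, the boundary of $\pi_1M_j$ is a 2-sphere \cite{BM}. If $M_j$ is an $I$-bundle over a closed surface, it is a circle. Otherwise $M_j$ is admissible and the boundary is neither of these. Two admissible manifolds are compared by Theorem \ref{main} and Proposition \ref{decide}.\qed

\subsection{Limit sets as subsets of the sphere.}

We first state precisely the condition in Theorem \ref{ambient}. The components of $\partial\wt M=\Omega$ now count as planes too, and we call them \emph{outer} planes. Isomorphisms and colourings must distinguish outer planes from the others. An outer plane has only a shell side, and coherence is required only on that side.

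Lemma \ref{planes} was proved for all boundary components of an elevated shell. So Lemma \ref{good} and Propositions \ref{local} and \ref{decide} hold in this setting with the same proofs, apart from one change. A collar block now has two planes with the same circle, and in Proposition \ref{local}(1) the colours of both, oriented like $x$ and $x'$, have to match.

\medskip\noindent{\bf Proof of Theorem \ref{ambient}.}
Since $\partial M$ is incompressible and $G$ has no parabolic elements, each outer plane $P$ is a Jordan domain in $S^2$ with boundary $\La_P$. These domains form a null family \cite{Mas}.

A homeomorphism of pairs $(S^2,\La)\to(S^2,\La')$ induces a bijection of outer planes, compatible with their circles. Distinct shell vertices have disjoint limit sets, because the path between them passes through two disjoint peripheral circles of a carpet. So an outer plane $P$ belongs to the unique shell vertex $w$ with $\La_P\subset\La_w$. By Lemma \ref{planes}, its incidences with strips and blocks are preserved as well. Hence Proposition \ref{natural} holds for homeomorphisms of pairs, with the outer planes included. The orbits of flags under such homeomorphisms then give a coherent colouring, as in Section 6.

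Conversely, given a coherent colouring, carry out the construction of Section 6. The good maps now match the outer planes too. We obtain a homeomorphism $f:\La\to\La'$ and a bijection $P\mapsto P'$ between the components of $\Omega$ and of $\Omega'$ such that $f(\La_P)=\La_{P'}$. Extend $f$ over each closed Jordan domain by the Schoenflies theorem. Both families of domains are null, so the resulting bijection of $S^2$ is continuous. It is therefore a homeomorphism.

Decidability follows from Proposition \ref{decide}.\qed

\begin{thebibliography}{HPW}

\bibitem[BN]{BN} J. Behrstock and W. Neumann, Quasi-isometric classification of graph manifold groups, \emph{Duke Math. J.} 141 (2008).

\bibitem[BM]{BM} M. Bestvina and G. Mess, The boundary of negatively curved groups, \emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem[Bow]{Bow} B. Bowditch, Cut points and canonical splittings of hyperbolic groups, \emph{Acta Math.} 180 (1998).

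\bibitem[Bro]{Bro} M. Brown, Some applications of an approximation theorem for inverse limits, \emph{Proc. Amer. Math. Soc.} 11 (1960).

\bibitem[CM]{CM} C. Cashen and A. Martin, Quasi-isometries between groups with two-ended splittings, \emph{Math. Proc. Cambridge Philos. Soc.} 162 (2017).

\bibitem[DG]{DG} F. Dahmani and V. Guirardel, The isomorphism problem for all hyperbolic groups, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem[Flo]{Flo} W. Floyd, Group completions and limit sets of Kleinian groups, \emph{Invent. Math.} 57 (1980).

\bibitem[Ha\"i]{Hai} P. Ha\"issinsky, Hyperbolic groups with planar boundaries, \emph{Invent. Math.} 201 (2015).

\bibitem[HLe]{HLe} P. Ha\"issinsky and C. Lecuire, Quasi-isometric rigidity of three manifold groups, arXiv:2005.06813.

\bibitem[HLu]{HLu} P. Ha\"issinsky and Y. Luo, Quasisymmetric universality, quasi-isometric classification and topological rigidity of Kleinian groups, arXiv:2608.12287.

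\bibitem[HPW]{HPW} P. Ha\"issinsky, L. Paoluzzi and G. Walsh, Boundaries of Kleinian groups, \emph{Illinois J. Math.} 60 (2016); arXiv:1609.02377.

\bibitem[Hem]{Hem} J. Hempel, \emph{3-Manifolds}, Ann. of Math. Studies 86, 1976.

\bibitem[JS]{JS} W. Jaco and P. Shalen, Seifert fibered spaces in 3-manifolds, \emph{Mem. Amer. Math. Soc.} 21 (1979).

\bibitem[JT]{JT} W. Jaco and J. Tollefson, Algorithms for the complete decomposition of a closed 3-manifold, \emph{Illinois J. Math.} 39 (1995).

\bibitem[Jak]{Jak} W. Jakobsche, Homogeneous cohomology manifolds which are inverse limits, \emph{Fund. Math.} 137 (1991).

\bibitem[Joh]{Joh} K. Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, 1979.

\bibitem[KM]{KM} D. Kazhdan and G. Margulis, A proof of Selberg's hypothesis, \emph{Mat. Sbornik} 75 (1968).

\bibitem[M\'S]{MS} A. Martin and J. \'Swi\k{a}tkowski, Infinitely-ended hyperbolic groups with homeomorphic Gromov boundaries, \emph{J. Group Theory} 18 (2015).

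\bibitem[Mas]{Mas} B. Maskit, Intersections of component subgroups of Kleinian groups, in \emph{Discontinuous groups and Riemann surfaces}, Ann. of Math. Studies 79, 1974.

\bibitem[Mat]{Mat} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd edition, Springer, 2007.

\bibitem[Moo]{Moo} R. L. Moore, Concerning upper semi-continuous collections of continua, \emph{Trans. Amer. Math. Soc.} 27 (1925).

\bibitem[Mor]{Mor} J. Morgan, On Thurston's uniformization theorem for three-dimensional manifolds, in \emph{The Smith conjecture}, Academic Press, 1984.

\bibitem[SC]{SC} \emph{There is no algorithm which decides whether the boundary of a hyperbolic group is simply connected}, arXiv:2612.50170.

\bibitem[\'Swi]{Swi} J. \'Swi\k{a}tkowski, Trees of metric compacta and trees of manifolds, \emph{Geom. Topol.} 24 (2020).

\bibitem[Thu]{Thu} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

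\bibitem[Wal]{Wal} F. Waldhausen, On irreducible 3-manifolds which are sufficiently large, \emph{Ann. of Math.} 87 (1968).

\bibitem[Why]{Why} G. T. Whyburn, Topological characterization of the Sierpi\'nski curve, \emph{Fund. Math.} 45 (1958).

\end{thebibliography}

\end{document}
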